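\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\J}{\mathcal J_f}
\DeclareMathOperator{\ARC}{ARC.dim}
\DeclareMathOperator{\Cdim}{C.dim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Julia sets of non-recurrent rational maps with conformal dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a rational map with no recurrent critical point in its Julia set $\J$. We show that $\J$ has Ahlfors-regular conformal dimension at most one if and only if $f$ is a crochet map, meaning that the Fatou set is non-empty and any two of its components are joined by a path meeting $\J$ in a countable set. Park proved this for hyperbolic post-critically finite maps. Here critical orbits in $\J$ may be infinite, there may be parabolic cycles, and $\J$ may be disconnected.

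The hypothesis cannot be dropped: a topological Collet--Eckmann map with a recurrent critical point in $\J$ always has Ahlfors-regular conformal dimension two.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Conformal dimension records how far the Hausdorff dimension of a fractal can be lowered by a quasi-symmetric change of metric. For a connected Julia set it lies between $1$ and $2$, and one would like to recognize the smallest value from the topology alone. Park \cite{Par} did this for hyperbolic post-critically finite rational maps: the Ahlfors-regular conformal dimension is one exactly for crochet maps. His proof uses finite graph models of the dynamics, and he expected it to extend to non-hyperbolic post-critically finite maps. In this paper we remove both hyperbolicity and post-critical finiteness.

\begin{theorem}\label{A}
Let $f$ be a non-recurrent rational map of degree at least two. The following are equivalent.
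\begin{enumerate}
\item $\ARC(\J)\le 1$.
\item $\Cdim(\J)\le 1$.
\item $f$ is a crochet map.
\item The topology of $\J$ has a basis of open sets with countable boundaries.
\item Every family of pairwise disjoint continua in $\J$ is countable.
\item The Fatou quotient of $f$ is a single point.
\end{enumerate}
\end{theorem}

Throughout, a \emph{continuum} is a compact connected set with more than one point. If $\J$ contains a continuum, both dimensions are at least one, so (1) and (2) become equalities. By (4), among non-recurrent maps these conditions depend only on the homeomorphism type of $\J$. We now explain the terms in the theorem.

\subsection*{Non-recurrent rational maps}
We call $f$ \emph{non-recurrent} if no critical point in $\J$ belongs to its own $\omega$-limit set. This class contains all post-critically finite maps, all geometrically finite maps and all semi-hyperbolic maps. The last are the non-recurrent maps without parabolic cycles.

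\subsection*{Conformal dimension}
For a compact metric space $X$, $\Cdim(X)$ is the infimum of the Hausdorff dimensions of the spaces quasi-symmetric to $X$. Restricting the infimum to Ahlfors-regular spaces gives $\ARC(X)\ge\Cdim(X)$; see \cite{MT}. Julia sets are uniformly perfect \cite{MR}, so $\ARC(\J)\le2$.

\subsection*{Crochet maps}
A path in $\hC$ is \emph{thin} if its image meets $\J$ in a countable set. We call $f$ a \emph{crochet map} if its Fatou set is non-empty and any two Fatou components are joined by a thin path. The \emph{Fatou quotient} is the quotient of $\hC$ by the smallest closed equivalence relation that collapses each Fatou component.

Crochet maps were introduced by Dudko, Hlushchanka and Schleicher in the post-critically finite setting, by means of invariant graphs of entropy zero. In that setting they proved that their definition is equivalent to the one above and to (6); see \cite[Theorem B]{DHS} and \cite[Section 7]{Par}. Thus Theorem~\ref{A} contains Park's theorem.

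\subsection*{Earlier work}
Carrasco Piaggio \cite{Car14} derived conformal dimension one from the existence of finite cut sets of bounded size at all scales. Semi-hyperbolic polynomials were treated in \cite{Car12,Kin}. Pilgrim and Thurston \cite{PT} related the conformal dimension of hyperbolic maps to energies of graph maps, which is the tool Park uses, and showed that bounded cut sets are not necessary. The analogue of Park's theorem for hyperbolic groups is due to Carrasco and Mackay \cite{CM}.

Recently Nekrashevych \cite{Nek1,Nek2} extended the description by energies to contracting self-similar groups, and so to subhyperbolic maps. A group-theoretic counterpart of (3)$\Rightarrow$(1) for post-critically finite maps, concerning automata of polynomial activity growth, is quoted in \cite{MNZ}. Energies and self-similar groups require a finite combinatorial model, which the maps in Theorem~\ref{A} need not have. Our proof uses neither, and it does not use the decomposition theorem of \cite{DHS}.

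\subsection*{Piercing sets}
A set $S$ \emph{pierces} a compact set $Z$ if it meets every continuum in $Z$. A \emph{microset} of a compact set $X\subset\C$ is a Hausdorff limit of non-empty sets
\[
r_k^{-1}(X-x_k)\cap\overline B(0,3),\qquad x_k\in\C,\quad 0<r_k\le\diam X .
\]
The upper bound in Theorem~\ref{A} comes from a criterion that asks for no quantitative control of the cut sets.

\begin{theorem}\label{B}
Let $X\subset\C$ be compact and uniformly perfect. If every microset of $X$ is pierced by a countable set, then $\ARC(X)\le1$.
\end{theorem}

\subsection*{Recurrent critical points}
A rational map is \emph{topological Collet--Eckmann} if there are $r,C>0$ and $\theta<1$ such that all components of $f^{-n}(B(y,r))$, for $y\in\J$ and $n\ge0$, have diameter at most $C\theta^n$. Semi-hyperbolic maps and Collet--Eckmann maps have this property \cite{PRS}.

\begin{theorem}\label{Cthm}
If a topological Collet--Eckmann map $f$ has a recurrent critical point in $\J$, then $\ARC(\J)=2$. Hence a topological Collet--Eckmann map has $\ARC(\J)\le1$ if and only if it is a semi-hyperbolic crochet map.
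\end{theorem}

There are Collet--Eckmann quadratic polynomials whose critical point is recurrent and lies in the Julia set \cite{AM}. Their Fatou set is connected, so they are crochet maps. Therefore Theorem~\ref{A} is false for general rational maps.

\subsection*{Proof of ``crochet $\Rightarrow$ dimension at most one''}
Theorem~\ref{B} is proved in Section~\ref{s:pierce}. In Sections~\ref{s:shrink} and~\ref{s:cluster} we show that the points joined to a given Fatou component by thin paths form a locally connected continuum, called a cluster. If there is only one cluster, a countable set pierces $\J$. In Section~\ref{s:crochet} we transfer this property to the microsets of $\J$.

\subsection*{Proof of ``not crochet $\Rightarrow$ dimension greater than one''}
If there are several clusters, we find in Section~\ref{s:noncrochet} either a horseshoe of separating clusters or a carpet-like subsystem. Each yields a non-constant H\"older function on $\hC$ that is constant on every Fatou component. The level sets of this function force $\Cdim(\J)>1$.

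\section{Piercing sets and combinatorial modulus}\label{s:pierce}

Let $X\subset\C$ be compact and uniformly perfect, and fix $p>1$ and $\lambda\ge1$. Let $\mathcal N\subset X$ be $\delta$-separated. A \emph{chain} is a finite sequence in $\mathcal N$ with steps of length at most $\lambda\delta$. A set or sequence \emph{crosses} $(x,r)$ if it meets both $\overline B(x,r)$ and $\C\setminus B(x,2r)$. Put
\[
m(x,r)=\min_w\sum_{y\in\mathcal N}w(y)^p,
\]
where $w\colon\mathcal N\to[0,\infty)$ ranges over the functions whose sum over the points of every chain crossing $(x,r)$ is at least $1$. We use the following consequence of the theorem of Carrasco Piaggio and Keith--Kleiner.

\begin{thm}[{\cite[Theorem 1.3]{Car13}}]\label{t:carrasco}
Suppose that, for each $\lambda$, we have $m(x,r)\to0$ as $\delta/r\to0$, uniformly in $\mathcal N$, $x$ and $r\le\diam X$. Then $\ARC(X)\le p$.
\end{thm}

The next proof uses logarithmic weights near cut points, as in \cite{Car14}. The idea of iterating a weight carried by balls of different sizes appears in \cite{EB}.

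\begin{proof}[Proof of Theorem~\ref{B}]
Fix $p>1$. Consider a family of open disks $D_i$ with weights $\rho_i\ge0$. We say that it \emph{charges} a compact set $E$ if there is a finite set $I$ of indices such that $E$ meets $D_i$ for each $i\in I$, the concentric disks $4D_i$, $i\in I$, are disjoint, and $\sum_{i\in I}\rho_i\ge1$. This is an open condition on $E$ in the Hausdorff topology.

\emph{Step 1: one microset.}
Let $Z$ be a microset, pierced by $\{s_1,s_2,\dots\}$. For each $l$ choose an integer $k_l$ with $100\,k_l^{1-p}<2^{-l-1}$. For $1\le j\le k_l$, cover the circle $|z-s_l|=4^{-j}$ by $100$ disks of radius $4^{-j}/8$ centered on it, and give these disks weight $1/k_l$. The resulting family has radii at most $1/32$, and $\sum\rho_i^p\le1/2$.

A continuum in $Z$ crossing $(0,1)$ contains some $s_l$ and meets all $k_l$ circles about it, so it is charged. These continua form a compact set in the Hausdorff topology. Hence a finite subfamily charges all of them. For some $\eta>0$, this subfamily also charges every finite sequence that crosses $(0,1)$, has steps at most $\eta$, and lies within $\eta$ of $Z$. Otherwise a Hausdorff limit of uncharged sequences would be an uncharged continuum in $Z$ crossing $(0,1)$.

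\emph{Step 2: uniformity.}
The microsets form a compact set in the Hausdorff topology, so finitely many of the families from Step~1 suffice for all of them. After rescaling, we obtain $c\in(0,1/32)$ with the following property. For every $x\in\C$ and $r\le\diam X$ there is a finite family of disks $D_i=B(x_i,r_i)$, with
\[
cr\le r_i\le r/32,\qquad \sum\rho_i^p\le\tfrac12,
\]
that charges every finite sequence in $X$ crossing $(x,r)$ with steps at most $cr$. Here we used that such a sequence has a consecutive part in $\overline B(x,3r)$ that still crosses $(x,r)$.

\emph{Step 3: recursion.}
Fix $\lambda,\delta,\mathcal N$, and let $m(r)=\sup_xm(x,r)$. Suppose $\lambda\delta\le cr$, and take the family from Step~2. Let $w_i$ realize $m(x_i,r_i)$. Since $\lambda\delta\le r_i$, it is supported in $4D_i$. A chain that crosses $(x,r)$ and meets $D_i$ also crosses $(x_i,r_i)$. Therefore $w=\max_i\rho_iw_i$ is admissible for $(x,r)$. As $w^p\le\sum\rho_i^pw_i^p$, we get
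\[
m(r)\le\tfrac12\sup\{m(s):cr\le s\le r/32\}.
\]
If instead $cr<\lambda\delta$, the indicator function of $\overline B(x,r)$ shows that $m(r)\le C$, where $C$ depends only on $\lambda$ and $c$. By induction, $m(r)\le C$ for all $r$, and $m(r)\le2^{-k}C$ whenever $\lambda\delta\le c^kr$. Theorem~\ref{t:carrasco} gives $\ARC(X)\le p$.
\end{proof}

\section{Shrinking of pull-backs}\label{s:shrink}

If $\J=\hC$, all six conditions of Theorem~\ref{A} fail. In Sections~\ref{s:shrink}--\ref{s:noncrochet}, $f$ is therefore a non-recurrent map with non-empty Fatou set. Distances are spherical unless stated otherwise. We refer to \cite{Mil} for the basic theory, including Sullivan's theorem that every Fatou component is eventually periodic.

\begin{thm}[Ma\~n\'e \cite{Man,ST}]\label{t:mane}
A non-recurrent map has no rotation domains. If $x\in\J$ is not a parabolic periodic point and $\varepsilon>0$, then $x$ has a connected neighborhood $U$ with the following properties. The components of $f^{-n}(U)$, $n\ge0$, have diameter at most $\varepsilon$; they are mapped onto $U$ with uniformly bounded degree; and their maximal diameter tends to $0$ as $n\to\infty$.
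\end{thm}

The conditions of Theorem~\ref{A} are unchanged under iteration and conjugation. So we assume that $\infty\notin\J$, that all periodic Fatou components are fixed, and that all parabolic periodic points are fixed with multiplier $1$.

Let $T$ be the union of a small disk about each attracting fixed point and a small attracting petal for each attracting direction of each parabolic point. We choose these as disjoint Jordan domains such that $f(T)\subset T$, every orbit in the Fatou set enters $T$, and $\overline T\cap\J$ is the set of parabolic points. Put $M=\hC\setminus T$. Then $f^{-1}(M)\subset M$.

\begin{defn}[Shrinking maps]
Let $Y$ be a compact metric space, let $Y'\subset Y$ be closed, and let $g\colon Y'\to Y$ be continuous and finite-to-one. A point of $Y$ is \emph{regular} if it has a neighborhood $O$ such that the maximal diameter of a connected subset of $g^{-n}(O)$ tends to $0$. If all points are regular, $g$ is \emph{shrinking}.
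\end{defn}

By Lebesgue's number lemma, a shrinking map admits $\delta>0$ and $\varepsilon_n\to0$ such that, for connected sets $E$ on which $g^n$ is defined,
\begin{equation}\label{e:shrink}
\diam g^n(E)\le\delta\quad\Longrightarrow\quad\diam E\le\varepsilon_n .
\end{equation}

\begin{lem}\label{l:isolated}
Let $P\subset Y'$ be finite with $g(P)\subset P$, and suppose that all points outside $P$ are regular. Suppose that $P$ has a compact neighborhood $N$ such that only the points of $P$ have an infinite forward orbit $y,g(y),g^2(y),\dots$ contained in $N$. Then $g$ is shrinking.
\end{lem}

\begin{proof}
The finite set $g^{-1}(P)\setminus P$ is disjoint from $N$. Choose a compact neighborhood $O'$ of it, disjoint from $N$, such that connected subsets of $g^{-i}(O')$ have diameter at most $\varepsilon_i'$, where $\varepsilon_i'\to0$.

The compact sets $N_j=\{y:y,g(y),\dots,g^j(y)\in N\}$ decrease to $P$. For a compact neighborhood $O\subset N$ of $P$, put $O_j=N_j\cap g^{-j}(O)$. For fixed $j$, the set $O_j$ decreases to $P$ as $O$ does. So we can choose $O$ such that all $O_j$ lie in any prescribed neighborhood of $P$. In particular we can arrange $g^{-1}(O_j)\subset N\cup O'$, and hence $g^{-1}(O_j)\subset O_{j+1}\cup O'$, for all $j$.

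Let $E\subset g^{-n}(O)$ be connected. Going backwards from $g^n(E)$, we see that either $E\subset N_n$, or $g^i(E)\subset O'\cap g^{-1}(N_{n-i-1})$ for some $i<n$. In the second case $\diam E\le\varepsilon_i'$, which is small if $i$ is large. For bounded $i$, the sets $g^{-i-1}(N_{n-i-1})$ decrease to finite sets as $n\to\infty$, and so does $N_n$. Thus $\diam E\to0$ uniformly.
\end{proof}

\begin{prop}\label{p:shrink}
The map $f\colon f^{-1}(M)\to M$ is shrinking. Moreover, for each $\eta>0$ there is $\eta'>0$ such that, for all $n\ge0$, a connected set $E$ with $f^n(E)\subset M$ and $\diam f^n(E)\le\eta'$ has diameter at most $\eta$.
\end{prop}

\begin{proof}
Non-parabolic points of $\J$ are regular by Theorem~\ref{t:mane}. Let $y\in M$ be a Fatou point. Critical orbits do not accumulate at $y$, and each visits $y$ at most once. So the pull-backs of a small disk about $y$ are parametrized by univalent branches of $z\mapsto f^{-n}(y+z^k)$, in a local coordinate, with $k$ bounded. These branches omit $\J$ and form a normal family. Their limits as $n\to\infty$ take values in $\J$, so they are constant. Hence $y$ is regular.

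An orbit that stays close to a parabolic point, other than the orbit of that point, enters $T$. So Lemma~\ref{l:isolated} applies with $P$ the set of parabolic points. The last assertion follows from \eqref{e:shrink} for large $n$, and from the fact that $f^n$ is finite-to-one for the remaining $n$.
\end{proof}

From now on, $\delta$ and $\varepsilon_n$ are the constants in \eqref{e:shrink} for this map. Recall that a path can be lifted under $f^n$, perhaps not uniquely, from any preimage of an endpoint.

\begin{lem}\label{l:string}
Fix finitely many paths in $M$. Call a concatenation $\beta_n\beta_{n+1}\cdots\beta_{n'}$ a \emph{string from level $n$} if each $\beta_j$ is a lift of one of these paths under $f^j$. There are numbers $\kappa_n\to0$ such that all strings from level $n$ have diameter at most $\kappa_n$.
\end{lem}

\begin{proof}
Choose $m\ge1$ with $\varepsilon_m\le\delta/2$. Cutting the given paths into pieces of diameter at most $\delta$, we find $n_0$ such that their lifts under $f^j$ have diameter at most $\delta/(2m)$ for $j\ge n_0$.

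We claim that strings from any level $n\ge n_0$ have diameter at most $\delta$, and argue by induction on the number of terms. The first $m$ terms contribute at most $\delta/2$. The rest is mapped by $f^m$ to a shorter string from level $n$, so it contributes at most $\varepsilon_m$. This proves the claim. Now $f^{n-n_0}$ maps a string from level $n$ to a string from level $n_0$, so we can take $\kappa_n=\varepsilon_{n-n_0}$ for $n\ge n_0$.
\end{proof}

\section{Clusters}\label{s:cluster}

Being joined by a thin path is an equivalence relation on $\hC$. A \emph{cluster} is an equivalence class that contains a Fatou component. For post-critically finite maps, closely related sets are built in stages in \cite{DHS}, and in \cite{CGZ} under the name of maximal Fatou chains.

Images and lifts of thin paths are thin. So $f$ maps each cluster onto a cluster, and the preimage of a cluster is a finite union of clusters. A periodic cluster contains a fixed Fatou component, so it is fixed. There are finitely many fixed clusters, and every cluster is eventually mapped to one of them.

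\begin{prop}\label{p:cluster}
Every cluster $K$ is a locally connected continuum. For each $\varepsilon>0$, any two sufficiently close points of $K$ are joined by a thin path of diameter less than $\varepsilon$.
\end{prop}

\begin{proof}
Let $A$ consist of one point on the boundary of each component of $T$. For each $y\in f^{-1}(A)$ lying in a fixed cluster, choose a thin path $\alpha_y$ from $A$ to $y$. We may take it in $M$: for each component of $T$ in turn, replace the part between the first and last visits to its closure by a boundary arc. Apply Lemma~\ref{l:string} to these paths.

Let $f^l(K)$ be fixed, and put $A_n=K\cap f^{-n}(A)$ for $n\ge l$. For $y\in A_{n+1}$, choose a lift of $\alpha_{f^n(y)}$ under $f^n$ that ends at $y$. It starts at a point of $A_n$, which we call the parent of $y$. For $y\in A_n$, let $\Omega(y)$ be the compact set of limits of descendants of $y$ whose levels tend to infinity.

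Let $z\in\Omega(y)$. Each point has finitely many children, so there is a line of descent $y=y_n,y_{n+1},\dots$ with $z\in\Omega(y_j)$ for all $j$. By Lemma~\ref{l:string}, the corresponding infinite concatenation converges to $z$. It is a thin path from $y$ to $z$ of diameter at most $\kappa_n$. In particular $\Omega(y)\subset K$.

We claim that the sets $\Omega(y)$, $y\in A_n$, cover $\overline K\cap\J$. Let $z\in\overline K\cap\J$. Fatou points are dense in the image of any non-constant thin path, so there is a Fatou point $z'\in K$ arbitrarily close to $z$. For large $j$ we have $f^j(z')\in T$ and $f^j(z)\notin T$. Follow the geodesic from $z'$ towards $z$ until it first meets $f^{-j}(\partial T)$. Then follow a lift of an arc of $\partial T$ to a point of $f^{-j}(A)$. This path is thin, so it ends in $A_j$. The diameter of its second part tends to $0$ as $j\to\infty$, by \eqref{e:shrink}. Thus $z$ is a limit of points of $A_j$ with $j\to\infty$, which proves the claim. Fatou points of $\overline K$ clearly lie in $K$, so $K$ is closed.

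The geodesic from any point to a nearest point of $\J$ is thin. Given $\eta>0$, it follows that $K$ is the union of the finitely many compact sets
\[
\{w\in K:\dist(w,\Omega(y))=\dist(w,\J)\le\eta\},\qquad y\in A_n,
\]
and finitely many closed disks of radius $\eta/2$ in the Fatou set. In each of these pieces, any two points are joined by a thin path of diameter at most $2\eta+2\kappa_n$. Two sufficiently close points of $K$ lie in pieces that intersect. This proves the last assertion, and local connectivity follows.
\end{proof}

\begin{coro}\label{c:rim}
If $f$ is a crochet map, then condition \textup{(4)} holds, and $\J$ is pierced by a countable set.
\end{coro}

\begin{proof}
The only cluster is closed and dense, so it is $\hC$. By Proposition~\ref{p:cluster}, a small circle about $z\in\J$ is uniformly approximated by a thin loop. The complementary component of the loop that contains $z$ is a small neighborhood of $z$, and its boundary meets $\J$ in a countable set. This gives (4). The union of the boundaries of a countable basis of such sets pierces $\J$.
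\end{proof}

\section{Conformal dimension of crochet maps}\label{s:crochet}

In this section distances are Euclidean. The next lemma is a form of the conformal elevator that allows parabolic points.

\begin{lem}\label{l:micro}
Let $Z$ be a microset of $\J$ and $z_0\in Z$. There is a non-constant holomorphic function $\varphi$ on a disk $U$ about $z_0$ such that $\varphi(Z\cap U)\subset\J$ or $\varphi(Z\cap U)\subset\R$.
\end{lem}

\begin{proof}
For points $x_k\in\J$ and bounded $r_k>0$, write
\[
Z(x_k,r_k)=\{z\in\C:\dist(x_k+r_kz,\J)=o(r_k)\}.
\]
The set $Z-z_0$ is contained in a set of this form, so it is enough to find $\varphi$ near $0$ for $Z(x_k,r_k)$. Passing to a subsequence only enlarges this set, and we do so freely. If $r_k\not\to0$, an affine $\varphi$ works. Assume $r_k\to0$.

\emph{Step 1: away from parabolic points.}
Let $\Pi$ be a union of small open disks about the parabolic points. By Theorem~\ref{t:mane}, there are $s>0$ and $N$ such that all pull-backs of $B(y,s)$, for $y\in\J\setminus\Pi$, are small and have degree at most $N$. They are simply connected, by induction, since each contains at most one critical value of $f$.

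Fix $s'\ll s$. Call a time $n$ \emph{good} for $k$ if
\[
f^n(x_k)\notin\Pi\qquad\text{and}\qquad f^n(B(x_k,r_k))\subset B(f^n(x_k),s').
\]
At a good time, the pull-back of $B(f^n(x_k),s)$ at $x_k$ contains an annulus surrounding $B(x_k,r_k)$ of modulus at least $\log(s/s')/(2\pi N^2)$. If $s'/s$ is small enough, this pull-back therefore contains $B(x_k,2r_k)$.

Large iterates of $B(x_k,r_k)$ cover $\J$, so there are finitely many good times. Let $n_k$ be one more than the last of them, or $0$ if there is none. The maps $h_k(z)=f^{n_k}(x_k+r_kz)$ are uniformly bounded and have uniformly bounded valence on $B(0,2)$. Put
\[
y_k=h_k(0),\qquad s_k=\max_{|z|\le1}|h_k(z)-y_k|.
\]
By Cartwright's theorem \cite{Hay}, holomorphic functions of bounded valence on $B(0,2)$ that are bounded by $1$ on $B(0,1)$ form a normal family. So $(h_k-y_k)/s_k$ converges to a non-constant $\psi$ with $\psi(0)=0$. This $\psi$ maps $Z(x_k,r_k)\cap\D$ into $Z(y_k,s_k)$. It now suffices to treat $Z(y_k,s_k)$, and we may assume $s_k\to0$. Since $n_k$ is not good, $y_k\in\Pi$ for large $k$.

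\emph{Step 2: near a parabolic point.}
We may assume that all $y_k$ lie in the disk about the parabolic point $0$, where $f(z)=z+az^{\nu+1}+\cdots$ with $a\ne0$. The Julia set is tangent at $0$ to the repelling directions $az^\nu>0$. So if $y_k/s_k$ converges to some $z_1\in\C$, then $z\mapsto a(z+z_1)^\nu$ maps $Z(y_k,s_k)$ into $\R$.

Otherwise we may assume that $s_k/|y_k|\to0$ and that the $y_k$ lie in one repelling petal. Let $\Phi$ be its Fatou coordinate. Then $\Phi$ is univalent on $B(y_k,c|y_k|)$ for a fixed $c>0$, and $\operatorname{Im}\Phi$ is bounded on the part of $\J$ in the petal. The inverse of $\Phi$ extends to a meromorphic function $\Psi$ on $\C$ with $f(\Psi(\zeta))=\Psi(\zeta+1)$. With $\tau_k=s_k\Phi'(y_k)$, Koebe's theorem gives
\[
\Phi(y_k+s_kz)=\Phi(y_k)+\tau_k(z+o(1))
\]
locally uniformly in $z$. If $\tau_k\to\infty$, the bound on $\operatorname{Im}\Phi$ shows that $Z(y_k,s_k)$ lies on a line.

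Finally, suppose $\tau_k\to\tau\in\C$. Let $m_k$ be the first time at which the orbit of $y_k$ leaves $\Pi$. The numbers $\Phi(y_k)+m_k$ are bounded, and we may assume that they converge to $\zeta$. Then
\[
f^{m_k}(y_k+s_kz)\longrightarrow\Psi(\zeta+\tau z)
\]
locally uniformly. If $\tau=0$, then $n_k+m_k$ is good for large $k$, contrary to the choice of $n_k$. So the limit is non-constant, and it maps $Z(y_k,s_k)$ into $\J$.
\end{proof}

\begin{coro}\label{c:upper}
If $f$ is a crochet map, then $\ARC(\J)\le1$.
\end{coro}

\begin{proof}
Let $S$ be a countable set piercing $\J$. Cover a microset $Z$ by finitely many disks $U$ as in Lemma~\ref{l:micro}. A continuum in $Z$ has a subcontinuum in some $U$, and its image under the corresponding $\varphi$ is a continuum in $\J$ or $\R$. So the union of the countable sets $\varphi^{-1}(S\cup\mathbb Q)$ pierces $Z$. Apply Theorem~\ref{B}.
\end{proof}

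\section{Conformal dimension of non-crochet maps}\label{s:noncrochet}

In this section $f$ has at least two clusters. A \emph{staircase} is a non-constant H\"older function $u\colon\hC\to\R$ that is constant on each Fatou component.

\begin{thm}\label{t:stair}
The map $f$ has a staircase.
\end{thm}

The theorem follows from Propositions~\ref{p:turb}, \ref{p:exact} and~\ref{p:carpet}.

\subsection{Holes and regions}
We use Janiszewski's theorem in the following form: if a finite union of disjoint compact sets separates two points of the sphere, then one of these sets does.

A \emph{side} of a cluster $K$ is a component $V$ of $\hC\setminus K$. By Proposition~\ref{p:cluster}, a Riemann map $\psi\colon\D\to V$ extends continuously to $\overline\D$. We call $H=\hC\setminus V$ a \emph{hole}, $K$ its \emph{rim}, and the annuli $\psi(\{t<|\zeta|<1\})$ its \emph{collars}. Note that $\partial H\subset K\subset H$.

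A \emph{region} is a component of the complement of finitely many clusters; we allow $\hC$. Equivalently, a region $W$ is the complement of finitely many disjoint holes, the \emph{holes of $W$}. Every cluster lies in $W$ or in one of its holes. Since $W$ is connected,
\begin{equation}\label{e:hole}
H\text{ is a hole of }W\iff W\text{ contains a collar of $H$ and misses the rim of }H.
\end{equation}

If $H$ has rim $K$, a narrow collar of $H$ avoids $f^{-1}(f(K))$, so it is mapped into one side of $f(K)$. We denote the corresponding hole by $f_*H$. If $W$ is a region, each component $W'$ of $f^{-n}(W)$ is a region, and $f^n\colon W'\to W$ is proper. Collapsing each hole to a point turns this map into a branched covering of spheres, which acts on holes by $f^n_*$. Its local degree at a hole $H$ is the degree with which an annulus around $H$ covers a narrow collar of $f^n_*H$. This does not depend on $W'$.

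For clusters $K,L$, let $[K,L]$ consist of $K$, $L$ and the clusters that separate them. It is linearly ordered by separation, and its order intervals are again of the form $[K',L']$. We have the intermediate value property
\begin{equation}\label{e:ivt}
f^n([K,L])\supset[f^n(K),f^n(L)].
\end{equation}
Indeed, if a cluster $L'$ separates $f^n(K)$ from $f^n(L)$, then $f^{-n}(L')$ separates $K$ from $L$, and so does one of its components.

\subsection{Turbulence}
We borrow a term from interval dynamics.

\begin{defn}[Turbulence]
The map $f$ is \emph{turbulent} if there are a fixed cluster $K$, a cluster $L$, a cluster $L'$ separating $K$ from $L$, and $n\ge1$, such that $f^n(L')=L$ and $f^n(L)=K$.
\end{defn}

\begin{prop}\label{p:turb}
If $f$ is turbulent, then it has a staircase.
\end{prop}

\begin{proof}
Let $W$ be the region with two holes $H_0$ and $H_1$ whose rims are $K$ and $L$. List in order the components of $f^{-n}(K\cup L)$ that belong to $[K,L]$. The list includes $K,L',L$, whose images are $K,L,K$. So there are two pairs of consecutive members with different images.

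The members of such a pair are not separated by any component of $f^{-n}(K\cup L)$. Hence they are rims of two holes of a single component of $f^{-n}(W)$. One of these holes contains $H_0$, and the other contains $H_1$. The two pairs thus give disjoint components $W^1,W^2\subset W$ of $f^{-n}(W)$.

Let $\mathcal X$ be the space of continuous functions $u\colon\hC\to[0,1]$ with $u=0$ on $H_0$ and $u=1$ on $H_1$. For $u\in\mathcal X$, the function $u\circ f^n$ on $\overline{W^i}$ is identically $0$ or identically $1$ on the boundary of each hole of $W^i$. Extend it to $\hC$ by these constants. The extension $v$ takes different values on $H_0$ and $H_1$, so one of $v$ and $1-v$ lies in $\mathcal X$. Call it $\Theta_iu$, and put $\Theta=(\Theta_1+\Theta_2)/2$.

Outside $W^i$, the function $\Theta_iu$ does not depend on $u$. Since $W^1$ and $W^2$ are disjoint, $\Theta$ contracts the uniform distance by the factor $1/2$. Let $u$ be its fixed point. If $\Lambda>1$ is a Lipschitz constant of $f^n$, then $\Theta$ multiplies Lipschitz constants by at most $\Lambda$. Comparing $u$ with $\Theta^ku_0$ for a Lipschitz $u_0\in\mathcal X$ gives
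\[
|u(x)-u(y)|\le2^{1-k}+C\Lambda^k\dist(x,y)\qquad\text{for all }k\ge0 .
\]
So $u$ is H\"older.

A Fatou component $U$ lies either in $W^i$ or in a hole of $W^i$, and it lies in at most one of $W^1,W^2$. Hence the oscillation of $u$ on $U$ is at most half its oscillation on $f^n(U)$. The supremum of these oscillations over all $U$ is therefore $0$.
\end{proof}

\subsection{Exact subsystems}
The following is a variant of a notion in \cite{CGZ}.

\begin{defn}[Subsystems]
A \emph{subsystem} consists of an iterate $F$ of $f$ and regions $W_0\supset W_1\supset\cdots$, such that $W_1$ is a component of $F^{-1}(W_0)$ and $W_{n+1}=W_1\cap F^{-1}(W_n)$ for all $n$. It is \emph{exact} if every hole of $W_0$ is a hole of $W_1$.
\end{defn}

Note that every $W_n$ is required to be connected. In any subsystem, \eqref{e:hole} gives the following.
\begin{equation}\label{e:persist}
\text{If $H$ and $F_*H$ are holes of $W_{n+1}$, then $H$ is a hole of $W_{n+2}$.}
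\end{equation}
So in an exact subsystem every hole of $W_n$ is a hole of $W_{n+1}$. Consequently, the shifts $(F,W_{k+n})$ and powers $(F^k,W_{kn})$ of an exact subsystem are exact.

\begin{prop}\label{p:exact}
If $f$ is not turbulent, there is an exact subsystem such that $W_0$ contains no fixed cluster.
\end{prop}

\begin{proof}
The constant sequence $\hC$ gives an exact subsystem. Choose an exact subsystem $(F,W_n)$ for which $W_0$ contains as few fixed clusters as possible, and suppose that it contains one, $K$. By minimality and shifting, $K\subset W_n$ for all $n$. We construct an exact subsystem with $W_0'\subset W_0\setminus K$, which is a contradiction.

\emph{Step 1: a fixed side of $K$.}
The map $F_*$ acts on the holes with rim $K$, and so on the sides of $K$. Suppose that a side has an infinite orbit $U_0,U_1,\dots$. For all large $j$, the side $U_j$ contains no component of $F^{-1}(K)$, so $F(U_j)=U_{j+1}$. By Montel's theorem, such a $U_j$ lies in the Fatou set, and hence in a cluster. That cluster is closed, so it meets $K$, which is absurd. Thus some side $V$ is periodic. Passing to a power, we may assume that $H_K=\hC\setminus V$ satisfies $F_*H_K=H_K$.

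\emph{Step 2: a subsystem adjacent to $K$.}
Let $V_0=V\cap W_0$. Its holes are $H_K$ and some holes of $W_0$. Let $V_n$ be the component of $F^{-n}(V_0)$ that has $H_K$ as a hole. It meets $W_n$, so $V_n\subset W_n$. In particular $V_1\subset V\cap W_1\subset V_0$, and it follows that $V_{n+1}\subset V_n$.

The degrees of the proper maps $F\colon V_{n+1}\to V_n$ do not increase, so they are constant for $n\ge a$, say. Then $V_{a+n+1}=V_{a+1}\cap F^{-1}(V_{a+n})$, and $(F,V_{a+n})$ is a subsystem.

For a hole $H$ of $V_a$, let $H^j$ be the hole of $V_{a+j}$ that contains it, and put $\phi(H)=F_*H^1$. Then $\phi$ is a self-map of the finite set of holes of $V_a$. Consider the branched covering of spheres induced by $F\colon V_{a+1}\to V_a$. Under it the preimage of $V_{a+j}$ is $V_{a+j+1}$, so complementary components are sent into complementary components. Therefore
\begin{equation}\label{e:phi}
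F_*H^{j+1}=\phi(H)^j .
\end{equation}

\emph{Step 3: periodic holes do not grow.}
Suppose $\phi^q(H)=H$. We show that $H^q=H$, and hence $H^1=H$. By \eqref{e:phi}, $F^q_*H^q=H$. So $F_*^{a+q}H^q=F^a_*H$, and this is a hole of $V_0$.

If it is a hole of $W_0$, then \eqref{e:hole} shows that $H$ is a hole of $W_a$ and $H^q$ is a hole of $W_{a+q}$. By exactness they are equal.

Otherwise $F^a_*H=H_K$. Let $L$ and $L_1$ be the rims of $H$ and $H^q$. Then $F^q(L_1)=L$ and $F^a(L)=K$. Suppose $H^q\ne H$. Then $H\neq H_K$, so $K$ is disjoint from $H^q$. Also $L_1\ne L$, because distinct holes with the same rim are not nested. As $L\subset H^q$, the cluster $L_1$ separates $K$ from $L$. Applying \eqref{e:ivt} repeatedly, we find clusters $L_{j+1}$ separating $K$ from $L_j$ with $F^q(L_{j+1})=L_j$. For $qj\ge a$ we have $F^{qj}(L_j)=L$ and $F^{qj}(L)=K$. So $f$ is turbulent, contrary to our assumption.

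\emph{Step 4: exactness.}
By \eqref{e:persist} and \eqref{e:phi}, the equality $\phi(H)^j=\phi(H)^{j+1}$ implies $H^{j+1}=H^{j+2}$. Choose $b$ such that $\phi^b(H)$ is periodic for every hole $H$ of $V_a$. By Step~3, $H^b=H^{b+1}$ for all these holes. Put
\[
W_0'=\hC\setminus\bigcup_HH^b,\qquad W_n'=V_{a+n}\cap F^{-n}(W_0').
\]
Then $V_{a+b}\subset W_0'\subset V_a\subset W_0\setminus K$. Each component of $W_n'$ is mapped onto $W_0'$, so it meets the connected subset $V_{a+b+n}$ of $W_n'$. Hence $W_n'$ is connected.

Finally, $W_1'$ contains a collar of $H^b=H^{b+1}$, because $V_{a+b+1}$ does. It misses the rim of this hole, because $F_*H^{b+1}=\phi(H)^b$ is a hole of $W_0'$. By \eqref{e:hole}, every hole of $W_0'$ is a hole of $W_1'$. So $W_1'\subset W_0'$, and $(F,W_n')$ is an exact subsystem.
\end{proof}

\subsection{The quotient of an exact subsystem}
We now collapse the holes and show that the quotient dynamics is shrinking. This plays the role of the expanding quotient in \cite{DHS}.

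\begin{prop}\label{p:carpet}
If $(F,W_n)$ is an exact subsystem and $W_0$ contains no fixed cluster, then $f$ has a staircase.
\end{prop}

\begin{proof}
Write $F=f^k$. The open set $T$ lies in the fixed clusters, so $\overline{W_0}\subset M$. Let $\mathcal H$ be the family of holes of all the $W_n$. Its members are pairwise disjoint. Every cluster is eventually fixed, so it lies in a member of $\mathcal H$. Since the Fatou set is dense, $\mathcal H$ is infinite. The \emph{level} of $H\in\mathcal H$ is the least $n$ such that $H$ is a hole of $W_n$. By \eqref{e:hole}, $F_*$ lowers a positive level by exactly one.

\emph{Step 1: the diameters of the holes tend to zero.}
By the Riemann--Hurwitz formula for $F\colon W_{n+1}\to W_n$, at most $2\deg F-2$ members of $\mathcal H$ have local degree greater than one. If $H$ has level $n$, the holes $H,F_*H,\dots,F^n_*H$ are distinct. So the local degree of $F^n$ at $H$ is at most a constant $D$.

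For each hole of $W_0$, consider the curves $\psi(\{|\zeta|=t\})$ bounding its collars, with $t$ close to $1$. As $\psi$ is uniformly continuous, each is a union of $N$ arcs of diameter at most $\delta$, with $N$ independent of $t$. A hole $H$ of level $n\ge1$ is separated from the holes of $W_0$ by a preimage of such a curve under $F^n$, made of at most $DN$ lifted arcs. This preimage has diameter at most $DN\varepsilon_{kn}$. Thus $\diam H\to0$ as $n\to\infty$. After a shift, we may assume that all holes of positive level have diameter less than $\delta$.

\emph{Step 2: the quotient map is shrinking.}
Let $\pi\colon\hC\to Y$ collapse each member of $\mathcal H$ to a point. By Step~1, $Y$ is compact and metrizable; fix a metric on it. Preimages of connected sets under $\pi$ are connected. We have $Y=\pi(\overline{W_1})$, and $F$ maps $H\cap\overline{W_1}$ into $F_*H$ for every $H\in\mathcal H$. So $g(\pi(z))=\pi(F(z))$, for $z\in\overline{W_1}$, defines a continuous finite-to-one map $g\colon Y\to Y$. The finite set $P=\pi(\hC\setminus W_0)$ satisfies $g(P)\subset P$. We check the hypotheses of Lemma~\ref{l:isolated}.

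A point $y\notin P$ has a neighborhood $O$ such that $\pi^{-1}(O)$ lies in $W_0$ and has diameter at most $\delta$. If $E\subset g^{-n}(O)$ is connected, then $\pi^{-1}(E)$ is a connected subset of $W_n$ that $F^n$ maps into $\pi^{-1}(O)$. So $\diam\pi^{-1}(E)\le\varepsilon_{kn}$, and $y$ is regular.

Choose $\eta>0$ such that the holes of level one are at distance more than $2\eta$ from $\partial W_0$. Take $\eta'\le\min(\eta,\delta)$ from Proposition~\ref{p:shrink}. Let $N_P$ be a compact neighborhood of $P$ such that $\pi^{-1}(N_P)$ lies within $\eta'$ of $\hC\setminus W_0$. Suppose that the orbit of some $y\notin P$ stays in $N_P$. This orbit avoids the holes of level one, so $y=\pi(z)$ with $z\in\bigcap W_n$.

Join $F^n(z)$ to a nearest point of $\partial W_0$ by a geodesic, and lift it under $F^n$ to a path $\sigma$ from $z$ to a point $e$. Then $\sigma\subset\overline{W_n}$, and $\diam F^j(\sigma)\le\eta$ for $0\le j\le n$. If $j<n$ and $F^{j+1}(e)\in\partial W_0$, then $F^j(e)\in\partial W_1$. This point is within $2\eta$ of $\partial W_0$, so it lies in $\partial W_0$. By downward induction, $e\in\partial W_0$. Hence $\dist(z,\partial W_0)\le\varepsilon_{kn}$ for all $n$, which contradicts $z\in W_0$. So $g$ is shrinking.

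\emph{Step 3: a H\"older metric.}
By \eqref{e:shrink} for $g$, there are $\rho>0$ and $m\ge1$ such that a connected set $E\subset Y$ with $\diam g^m(E)\le\rho$ has diameter at most $\rho/3$. For $j\ge1$, let $R_j$ be the set of pairs of points that lie in a connected set $E$ with $\diam g^{jm}(E)\le\rho$. These relations are reflexive and symmetric, their intersection is the diagonal, and
\[
R_{j+1}\circ R_{j+1}\circ R_{j+1}\subset R_j .
\]
By Frink's metrization lemma \cite[Lemma 6.12]{Kel}, these properties give a metric $d$ on the set $Y$ with $d\le2^{-j}$ on $R_j$.

Let $\Lambda>1$ be a Lipschitz constant of $F$, and let $\sigma\subset\hC$ be a geodesic of length at most $c\Lambda^{-n}$. If $\sigma\subset W_n$, then $g^n(\pi(\sigma))$ is the image under $\pi$ of a set of diameter at most $c$. Otherwise, $F^n$ maps $\sigma\cap W_n$ into the closed $c$-neighborhood of $\hC\setminus W_0$. Then $g^n(\pi(\sigma))$ is a connected subset of the image of this neighborhood, and this image decreases to $P$ as $c\to0$. So if $c$ is small enough, $\diam g^n(\pi(\sigma))\le\rho$ in both cases. Thus
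\[
\dist(x,y)\le c\Lambda^{-jm}\quad\Longrightarrow\quad d(\pi(x),\pi(y))\le2^{-j}.
\]
For any $y_0\in Y$, the function $u(x)=d(y_0,\pi(x))$ is a staircase.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
The last ingredient is a version of Pansu's length--area argument; compare \cite{Pan} and \cite[Section 4.1]{MT}.

\begin{lem}\label{l:lower}
If $f$ has a staircase $u$ of H\"older exponent $\alpha\in(0,1]$, then $\J$ contains uncountably many disjoint continua, and $\Cdim(\J)\ge2/(2-\alpha)>1$.
\end{lem}

\begin{proof}
Choose an interval $[t_0,t_1]$ with $t_0<t_1$, and two disks on which $u<t_0$ and $u>t_1$ respectively. The function $u$ takes countably many values on the Fatou set. For every other $t\in[t_0,t_1]$, the level set $u^{-1}(t)$ lies in $\J$ and separates the two disks. So does one of its components, $C_t$. The continua $C_t$ are disjoint, and their diameters are bounded below.

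Put $p=2/(2-\alpha)$. Let $d'$ be a metric on $\J$ quasi-symmetric to the spherical one, and suppose that its Hausdorff dimension is less than $p$. The $d'$-diameters of the $C_t$ are at least some $c>0$. By the $5r$-covering lemma, $\J$ has a finite cover by balls $B_i=B_{d'}(x_i,5r_i)$ such that the balls $B_{d'}(x_i,r_i)$ are disjoint and $\sum r_i^p$ is as small as we like.

Let $s_i$ be the spherical diameter of $B_i$. For $j\ne i$ we have $d'(x_i,x_j)\ge r_i$, so quasi-symmetry gives $\dist(x_i,x_j)\ge\kappa s_i$ with a constant $\kappa>0$. The spherical disks $B(x_i,\kappa s_i/2)$ are therefore disjoint, and $\sum s_i^2$ is bounded independently of the cover. For each $t$ as above, $c\le\sum_{i:\,t\in u(B_i)}10r_i$. Integrating in $t$ and using H\"older's inequality, we obtain
\[
c(t_1-t_0)\le C\sum r_is_i^\alpha\le C\Big(\sum r_i^p\Big)^{1/p}\Big(\sum s_i^2\Big)^{\alpha/2}.
\]
The right side can be made arbitrarily small, a contradiction.
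\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
We may assume that the Fatou set is non-empty. Suppose that (3) holds. Corollary~\ref{c:upper} gives (1), and hence (2). Corollary~\ref{c:rim} gives (4). Condition (4) implies (5), since it provides a countable piercing set. The image of a thin path in the Fatou quotient is a countable connected subset of a metrizable space, so it is a point. As the Fatou set is dense, (6) follows.

Suppose that (3) fails. By Theorem~\ref{t:stair} there is a staircase. It descends to a non-constant function on the Fatou quotient, so (6) fails. By Lemma~\ref{l:lower}, (2) and (5) fail, and hence so do (1) and (4).
\end{proof}

\section{Recurrent critical points}\label{s:recurrent}

\subsection{Proof of Theorem~\ref{Cthm}}
We may assume $\J\subset\C$, and we use Euclidean distances. Let $c\in\J$ be a recurrent critical point. For $x\in\J$, let $\deg(x,n,t)$ be the degree of $f^n$ on the component of $f^{-n}(B(f^n(x),t))$ containing $x$.

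A small disk $B(y,t)$ with $y\in\J$ stays small under a number of iterates comparable to $\log(1/t)$. So the hypothesis gives $\beta>0$ such that its pull-backs under $f^n$ have diameter at most $C\theta^nt^\beta$. In particular, for small $t$ they are simply connected and contain no critical point of the Fatou set.

\emph{Step 1: large but controlled degree.}
Let $s$ be small. Choose $m=O(\log(1/s))$ such that the pull-backs under $f^m$ of all disks $B(y,\sqrt s)$, $y\in\J$, have diameter less than $s$. A critical point in $\J$ needs time at least a constant multiple of $\log(1/\varepsilon)$ to return within distance $\varepsilon$ of itself \cite[Lemma 1]{Prz}. So along $m$ successive pull-backs of $B(y,\sqrt s)$, each critical point is met a bounded number of times. Hence there is $D$, independent of $s$, with
\[
\deg(c,n,\sqrt s)\le
\begin{cases}D&\text{if }n\le m,\\ D\deg(c,n-m,s)&\text{if }n>m.\end{cases}
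\]
On the other hand, $\deg(c,n,s)$ is unbounded in $n$. To see this, pull back $B(c,s/2)$ along a return of $c$, pull back the resulting neighborhood of $c$ along a return of $c$ to it, and so on. The degree at least doubles each time.

Given $N\ge2$, take the least $n$ with $\deg(c,n,s)\ge N$. Then $N\le\deg(c,n,t)\le DN$ for $s\le t\le\sqrt s$. This degree is monotone in $t$. So it has a constant value $\nu\in[N,DN]$ on an interval $[t/R,Rt]\subset[s,\sqrt s]$, where $R\to\infty$ as $s\to0$. We let $s\to0$ along a sequence on which $\nu$ is constant.

\emph{Step 2: rescaling.}
Put $y=f^n(c)$. Let $\chi$ be a Riemann map from $\D$ onto the pull-back of $B(y,Rt)$ at $c$, with $\chi(0)=c$. Then $b=(f^n\circ\chi-y)/(Rt)$ is a Blaschke product of degree $\nu$, with $b(0)=0$. By the choice of $t$ and $R$, the set $\{|b|<R^{-2}\}$ is connected. It is covered by the disks of radius $2R^{-2/\nu}$ about the zeros of $b$, so all zeros are $O(R^{-2/\nu})$. After rotating $\chi$, it follows that $R\,b(R^{-1/\nu}z)\to z^\nu$. With $\rho=\chi'(0)R^{-1/\nu}$, Koebe's theorem gives
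\[
\frac{f^n(c+\rho z)-y}{t}\longrightarrow z^\nu
\]
locally uniformly on $\C$.

Pass to a subsequence along which $(\J-y)/t$ and $(\J-c)/\rho$ converge to closed sets $Z'$ and $Z$. Since $\J$ is completely invariant, $Z$ contains every $z$ with $z^\nu\in Z'$. Since $\J$ is uniformly perfect, $Z'$ meets every annulus $a\le|w|\le C_0a$, with $C_0$ depending only on $f$. So $Z$ contains the vertices of a regular $\nu$-gon centered at $0$ in every annulus $a\le|z|\le C_0^{1/\nu}a$. Letting $N\to\infty$, we conclude that $\C$ is a weak tangent of $\J$.

The conformal Assouad dimension does not increase on passing to a weak tangent, and for uniformly perfect compact planar sets it equals $\ARC$; see \cite[Chapters 2 and 6]{MT}. Hence $\ARC(\J)=2$. The second assertion follows from Theorem~\ref{A}, because a topological Collet--Eckmann map has no parabolic cycle. \qed

\subsection{Notes on the remaining maps}
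Theorems~\ref{A} and~\ref{Cthm} decide whether $\ARC(\J)\le1$ for every map that is non-recurrent or topological Collet--Eckmann. They do not cover maps with rotation domains or infinitely renormalizable polynomials. Nor do they decide whether $\Cdim(\J)\le1$ for a topological Collet--Eckmann crochet map with a recurrent critical point in $\J$.

\begin{thebibliography}{Car14}

\bibitem[AM]{AM} A. Avila and C. G. Moreira, \emph{Statistical properties of unimodal maps: the quadratic family}, Ann. of Math. 161 (2005).

\bibitem[Car12]{Car12} M. Carrasco Piaggio, \emph{Conformal dimension and combinatorial modulus of compact metric spaces}, C. R. Math. Acad. Sci. Paris 350 (2012).

\bibitem[Car13]{Car13} M. Carrasco Piaggio, \emph{On the conformal gauge of a compact metric space}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\bibitem[Car14]{Car14} M. Carrasco Piaggio, \emph{Conformal dimension and canonical splittings of hyperbolic groups}, Geom. Funct. Anal. 24 (2014).

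\bibitem[CM]{CM} M. Carrasco and J. M. Mackay, \emph{Conformal dimension of hyperbolic groups that split over elementary subgroups}, Invent. Math. 227 (2022).

\bibitem[CGZ]{CGZ} G. Cui, Y. Gao and J. Zeng, \emph{Invariant graphs in Julia sets and decompositions of rational maps}, arXiv:2408.12371.

\bibitem[DHS]{DHS} D. Dudko, M. Hlushchanka and D. Schleicher, \emph{A canonical decomposition of postcritically finite rational maps and their maximal expanding quotients}, arXiv:2209.02800.

\bibitem[EB]{EB} S. Eriksson-Bique, \emph{Equality of different definitions of conformal dimension for quasiself-similar and CLP spaces}, Ann. Fenn. Math. 49 (2024).

\bibitem[Hay]{Hay} W. K. Hayman, \emph{Multivalent functions}, 2nd ed., Cambridge Univ. Press, 1994.

\bibitem[Kel]{Kel} J. L. Kelley, \emph{General topology}, Van Nostrand, 1955.

\bibitem[Kin]{Kin} K. Kinneberg, \emph{Conformal dimension and boundaries of planar domains}, Trans. Amer. Math. Soc. 369 (2017).

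\bibitem[MT]{MT} J. M. Mackay and J. T. Tyson, \emph{Conformal dimension: theory and application}, Univ. Lecture Ser. 54, Amer. Math. Soc., 2010.

\bibitem[Ma\~n]{Man} R. Ma\~n\'e, \emph{On a theorem of Fatou}, Bol. Soc. Brasil. Mat. 24 (1993).

\bibitem[MR]{MR} R. Ma\~n\'e and L. F. da Rocha, \emph{Julia sets are uniformly perfect}, Proc. Amer. Math. Soc. 116 (1992).

\bibitem[MNZ]{MNZ} N. Matte Bon, V. Nekrashevych and T. Zheng, \emph{Liouville property for groups and conformal dimension}, arXiv:2305.14545.

\bibitem[Mil]{Mil} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton Univ. Press, 2006.

\bibitem[Nek1]{Nek1} V. Nekrashevych, \emph{Conformal dimension and self-similar groups}, arXiv:2610.19260.

\bibitem[Nek2]{Nek2} V. Nekrashevych, \emph{Polytopal substitutions and conformal dimension}, arXiv:2610.31530.

\bibitem[Pan]{Pan} P. Pansu, \emph{Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative}, Ann. Acad. Sci. Fenn. Ser. A I Math. 14 (1989).

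\bibitem[Par]{Par} I. Park, \emph{Julia sets with Ahlfors-regular conformal dimension one}, arXiv:2209.13384.

\bibitem[PT]{PT} K. M. Pilgrim and D. P. Thurston, \emph{Ahlfors-regular conformal dimension and energies of graph maps}, arXiv:2112.09041.

\bibitem[Prz]{Prz} F. Przytycki, \emph{Lyapunov characteristic exponents are nonnegative}, Proc. Amer. Math. Soc. 119 (1993).

\bibitem[PRS]{PRS} F. Przytycki, J. Rivera-Letelier and S. Smirnov, \emph{Equivalence and topological invariance of conditions for non-uniform hyperbolicity in the iteration of rational maps}, Invent. Math. 151 (2003).

\bibitem[ST]{ST} M. Shishikura and Tan Lei, \emph{An alternative proof of Ma\~n\'e's theorem on non-expanding Julia sets}, in: The Mandelbrot set, theme and variations, London Math. Soc. Lecture Note Ser. 274, 2000.

\end{thebibliography}

\end{document}
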